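\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{questintro}[thmintro]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathcal T}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Mps}{\overline M^{\mathrm{ps}}}

\title[Hyperbolic quotients in genus three]{Hyperbolic quotients of the genus three\\ mapping class group}
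\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of the closed surface of genus three has non-elementary hyperbolic quotients. No infinite hyperbolic quotient of a mapping class group was previously known in genus at least three. We also determine which subsurface subgroups remain infinite in our quotients, confirming the genus three case of a conjecture of Behrstock--Hagen--Martin--Sisto.

The quotients are Dehn fillings of the quotient by fifth powers of Dehn twists, which we show to be CAT(0) and relatively hyperbolic. The main tool is a non-positively curved K\"ahler metric coming from the Hodge theory of the Fibonacci representation.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The Dehn filling theorem of Osin \cite{Osi07} and Groves--Manning \cite{GM} turns a relatively hyperbolic group with residually finite peripherals into a hyperbolic group, by killing a deep finite-index subgroup of each peripheral. Mapping class groups are almost never relatively hyperbolic, and a substitute based on hierarchical hyperbolicity has been developed for them in \cite{DHS,BHMS,MS}. Its first step kills large powers of Dehn twists. For the five-holed sphere this step already produces a hyperbolic group, as does its analogue for the short hierarchically hyperbolic groups studied by Mangioni and Sisto \cite{MS}. For larger surfaces further steps are needed, and these rely on residual finiteness assumptions. In this paper we obtain hyperbolic quotients in genus three with no such assumption.

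\subsection*{Hyperbolic quotients}
Behrstock, Hagen, Martin, and Sisto asked whether the mapping class group of every closed surface of positive genus has an infinite hyperbolic quotient \cite[Question 11]{BHMS}. They settled genus two, and pointed out that no example was known in any higher genus. Our main result provides one.

\begin{thmintro}\label{thmintro:main}
The mapping class group of the closed orientable surface of genus three surjects onto a non-elementary hyperbolic group.
\end{thmintro}

For a subsurface $Z\subseteq S$, let $\MCG(Z|S)$ be the group of mapping classes supported on $Z$. Call $Z$ \emph{duplicable} if it is disjoint from, and not isotopic to, one of its translates. In that case $\MCG(Z|S)$ commutes with one of its conjugates, so it is virtually cyclic in every hyperbolic quotient. According to \cite[Conjecture 14]{BHMS}, in genus at least three there should be a hyperbolic quotient in which exactly the duplicable subsurfaces have finite image. We prove this in genus three.

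\begin{thmintro}[see Theorem~\ref{thm:filling}]\label{thmintro:largest}
The epimorphism $\phi$ in Theorem~\ref{thmintro:main} can be chosen with the following property. If $Z$ is a connected essential subsurface other than a pair of pants, then $\phi(\MCG(Z|S))$ is finite if and only if $Z$ is duplicable.
\end{thmintro}

The restrictions on $Z$ are necessary. For instance, a pair of pants bounded by three separating curves is not duplicable, although each of its boundary annuli is.

A group is \emph{fully residually non-elementary hyperbolic} if each of its finite subsets injects into some non-elementary hyperbolic quotient.

\begin{corintro}[see Corollary~\ref{cor:residual}]\label{corintro:residual}
The mapping class group of a genus three surface with finitely many punctures is fully residually non-elementary hyperbolic. So is the Torelli group of the closed surface of genus three.
\end{corintro}

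\subsection*{The quotient by fifth powers}
\subsubsection*{Main result}
Instead of large powers of Dehn twists, we kill their fifth powers. This exponent is small enough for every one-holed torus to have finite image, which removes most of the commutation between infinite subgroups. In genus three, all that remains comes from \emph{halving} multicurves, which cut the surface into two pieces of Euler characteristic $-2$. The two halves are either two-holed tori or four-holed spheres.

\begin{thmintro}[see Theorems~\ref{thm:CY} and~\ref{thm:relhyp}]\label{thmintro:relhyp}
Let $\Gamma$ be the quotient of the genus three mapping class group by the fifth powers of all Dehn twists.
\begin{enumerate}
\item $\Gamma$ acts geometrically on a simply connected K\"ahler manifold of complex dimension six and non-positive sectional curvature.
\item $\Gamma$ is hyperbolic relative to the images of the stabilisers of the two kinds of halving multicurve. These subgroups are virtually cocompact lattices in $\mathrm{PU}(2,1)^2$ and $\mathrm{PU}(1,1)^2$.
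\end{enumerate}
\end{thmintro}

The peripherals are residually finite, so the classical Dehn filling theorem applies to $\Gamma$ and gives Theorem~\ref{thmintro:main}.

\subsubsection*{Tools and techniques}
The rotating families used in \cite{DHS,BHMS,MS} require large exponents, so we take a different route. The Fibonacci quantum representation factors through $\Gamma$ and underlies a variation of Hodge structure. We show that, over the moduli space of pseudostable curves, this variation satisfies the hypotheses of the following result, which may be of independent interest.

\begin{thmintro}[see Theorem~\ref{thm:curvature}]\label{thmintro:curvature}
Let $M$ be a compact complex manifold with a polarised complex variation of Hodge structure of weight two, such that $h^{2,0}=1$ and the Kodaira--Spencer map $TM\to\Hom(H^{2,0},H^{1,1})$ is an isomorphism. Then the curvature form of $H^{2,0}$ is a K\"ahler metric of non-positive sectional curvature. Moreover, every flat plane in the universal cover lies in a holomorphic, totally geodesic bidisc.
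\end{thmintro}

We then locate the bidiscs. A bidisc meets the locus of singular curves in a grid of horizontal and vertical discs, and the two families of vanishing cycles fill the two halves of the surface.

\subsubsection*{Comparison with known results}
In genus two, the quotient by suitable large powers of Dehn twists is relatively hyperbolic \cite[Theorem 4]{BHMS}, and our last step is modelled on that case. In higher genus, hyperbolic quotients were constructed in \cite[Theorem 6]{BHMS} under the assumption that all hyperbolic groups are residually finite. A counterexample to this assumption has since been announced \cite{Ope}.

The orbifold we use is due to Deroin and March\'e \cite{DM}, who extended a construction of Livn\'e and showed that it is a ball quotient for five surfaces of lower complexity. The variation of Hodge structure is due to Godfard \cite{God23,God24}, who also computed its Hodge numbers. Our curvature formula is the analogue of Strominger's formula in special geometry \cite{Str}. The maximum principle behind Theorem~\ref{thmintro:curvature} is of Ahlfors--Schwarz type, and parallels known estimates for maximal submanifolds of real pseudo-hyperbolic spaces \cite{Ish,LT}. The use of Weil--Petersson curvature in Lemma~\ref{lem:infinite} is in the spirit of Yang's theorem on polydiscs \cite{Yan}.

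\subsection*{Future directions}
We do not settle the question in genus at least four. There the Fibonacci variation has higher weight, and the product regions overlap along infinite subgroups, so neither of our two main steps applies.

\begin{questintro}
Does the mapping class group of genus four have an infinite hyperbolic quotient?
\end{questintro}

Our quotients of punctured mapping class groups virtually factor through the closed surface, so we also ask:

\begin{questintro}
Does the mapping class group of the once-punctured surface of genus three have a hyperbolic quotient in which the point-pushing subgroup is infinite?
\end{questintro}

\subsection*{Outline}
Section~\ref{sec:background} recalls the Fibonacci representation and describes the manifold $X$ on which $\Gamma$ acts. Section~\ref{sec:curvature}, which can be read independently, proves Theorem~\ref{thmintro:curvature}. In Section~\ref{sec:CY} we check its hypotheses for $X$. Section~\ref{sec:flats} classifies the flats of $X$ and completes the proof of Theorem~\ref{thmintro:relhyp}. The hyperbolic quotients are constructed in Section~\ref{sec:filling}.

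\section{The level five moduli space}\label{sec:background}

\begin{notation}
Let $S$ be the closed oriented surface of genus three, let $G$ be its orientation-preserving mapping class group, and let $\T$ be its Teichm\"uller space. Curves and subsurfaces are essential, and are considered up to isotopy. Let $DT_5\unlhd G$ be generated by the fifth powers of all Dehn twists $T_c$. Set $\Gamma=G/DT_5$, and let $r_c\in\Gamma$ be the image of $T_c$.
\end{notation}

\subsection{The Fibonacci representation}
Let $\rho\colon G\to \mathrm{PGL}(V)$ be the $\mathrm{SO}(3)$ quantum representation of level five \cite{BHMV}. Up to complex conjugation it has two Galois conjugates, and we use the non-unitary one. We need the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item For every multicurve $\mu$ there is a decomposition $V=\bigoplus_\lambda V(\mu,\lambda)$ into \emph{blocks}, indexed by the colourings $\lambda\colon\mu\to\{0,\tau\}$. Each block is the tensor product of spaces attached to the components of $S-\mu$ with their coloured boundaries. This is compatible with enlarging $\mu$ and with the action of mapping classes.
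\item There is a primitive fifth root of unity $\zeta$ such that $\rho(T_c)$ lifts to the operator acting by $1$ where $c$ has colour $\tau$, and by $\zeta$ where $c$ has colour $0$. We always use this lift. In particular, $\rho$ factors through $\Gamma$.
\item\label{F:dimensions} The space of a pair of pants is zero if exactly one boundary curve has colour $\tau$, and is a line otherwise. The space of a one-holed torus is a line if the boundary has colour $\tau$, and is an irreducible two-dimensional representation otherwise. The space of a four-holed sphere is a plane if all boundary curves have colour $\tau$, and has dimension at most one otherwise.
\item\label{F:triangle} On the plane attached to a four-holed sphere, the pure mapping class group acts projectively as the Fuchsian triangle group $(5,5,5)$, which uniformises $\overline M_{0,4}$ with three cone points of order five.
\item\label{F:irreducible} $\rho$ is irreducible.
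\end{enumerate}
The first three properties are part of the construction in \cite{BHMV}. For \ref{F:triangle} see \cite{DM}, and for \ref{F:irreducible} see \cite{LW}.

\subsection{Pseudostable curves}
A connected, reduced, projective curve of arithmetic genus three is \emph{pseudostable} if its singularities are nodes and ordinary cusps, its dualising sheaf is ample, and no subcurve of arithmetic genus one meets the rest in a single point. In particular it has no separating nodes. These curves form a smooth, proper Deligne--Mumford stack with projective coarse space $\Mps$, in which the singular curves form an irreducible divisor. Replacing elliptic tails by cusps defines a morphism $\overline M_3\to\Mps$. See \cite{Sch,HH}.

If $C$ has $k$ nodes and $j$ cusps, the base of its versal deformation is the germ at the origin of
\begin{equation}\label{eq:chart}
\C^k\times(\C^2)^j\times\C^{6-k-2j}.
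\end{equation}
The first factors deform the singularities, as $xy=t$ and $y^2=x^3+ax+b$, and the last one deforms the pointed normalisation of $C$. In a nearby smooth curve, the Milnor fibres are $k$ annuli and $j$ one-holed tori, all disjoint. The locus of smooth curves in \eqref{eq:chart} has fundamental group $\Z^k\times B_3^j$, where $B_3$ is the braid group. Its standard generators act as Dehn twists about non-separating curves in the Milnor fibres.

The Shephard group $W=\langle a,b\mid aba=bab,\ a^5=1\rangle$ has order $600$. It acts faithfully on $\C^2$ as a complex reflection group with twelve mirrors, and the quotient map $\C^2\to\C^2/W\cong\C^2$ is branched with order five along the discriminant of the cusp \cite{Cox,OS}. Up to Galois conjugacy, this is the only irreducible two-dimensional representation of $B_3$ in which the generators have eigenvalues $1$ and $\zeta$.

The manifold in the next statement is the universal cover of the elliptic tail contraction of \cite[Section 2.3]{DM}. We give a proof because we need its charts.

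\begin{prop}\label{prop:X}
There is a simply connected complex manifold $X$, with a proper and cocompact holomorphic action of $\Gamma$, such that:
\begin{enumerate}
\item $X/\Gamma=\Mps$, and the preimage of $M_3$ is $X^\circ=\T/DT_5$;
\item near a point over a curve with $k$ nodes and $j$ cusps, $X$ is a germ of the form \eqref{eq:chart}, which maps to the base of the versal deformation as the quotient by the reflection group $L=(\Z/5)^k\times W^j$;
\item some finite-index normal subgroup $\Gamma_0\unlhd\Gamma$ acts freely, and $M=X/\Gamma_0$ is projective.
\end{enumerate}
\end{prop}

\begin{proof}
The composition $\Z^k\times B_3^j\to G\to\mathrm{PGL}(V)$ factors through $L$, and we first show that it is injective on $L$. Let $\mu$ consist of the cores of the annuli and the boundaries of the tori, and complete $\mu$ to a pants decomposition. By \ref{F:dimensions}, colouring every curve $\tau$ gives a non-zero block. The same is true if we change the colour of one curve $c\in\mu$ to $0$, unless $c$ has the same pair of pants on both sides. In that case we also give colour $0$ to the third boundary curve of this pair of pants, which is not in $\mu$. Hence $V(\mu,\lambda)\ne0$ whenever $\lambda$ takes the value $0$ at most once. Now $L$ acts trivially on the block with no $0$. On a block with a single $0$, it acts through a faithful representation of the corresponding factor. This proves injectivity. It also shows that the twist about the boundary of a one-holed torus has order five in $W$. Thus $DT_5$ is generated by fifth powers of non-separating twists.

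By Selberg's lemma, $\rho(G)$ has a torsion-free normal subgroup of finite index. Let $G_0\unlhd G$ consist of the mapping classes that are sent into this subgroup and act trivially on $H_1(S;\Z/5)$. Then $G_0$ is torsion-free and contains $DT_5$. Let $M$ be the normalisation of $\Mps$ in $\T/G_0$.

The local orbifold fundamental group of $M_3$ near a curve $C$ is an extension of $\Aut(C)$ by $\Z^k\times B_3^j$. Consider an element of it whose monodromy lies in $G_0$. This mapping class preserves the union of the Milnor fibres and is periodic on its complement. It is therefore trivial on the complement \cite[Theorem 1.2]{Iva}, so our element lies in $\Z^k\times B_3^j$. Its image under $\rho$ has finite order, and so is trivial. Hence the preimage of $G_0$ is exactly the kernel of $\Z^k\times B_3^j\to L$, and $M$ is smooth, with charts as in (2).

Finally, the meridians of the divisor $M-\T/G_0$ are the fifth powers of non-separating twists. Therefore $\pi_1(M)=G_0/DT_5$, and we take $X$ to be the universal cover of $M$.
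\end{proof}

\subsection{Strata and vanishing subsurfaces}\label{subsec:strata}
A \emph{stratum} of $X$ is a connected component of the locus of curves of a given topological type. It is locally identified with the Teichm\"uller space of the pointed normalisation.

To keep track of markings, let $q\colon\widehat X\to X$ be the branched cover obtained by completing $\T\to X^\circ$ in the sense of Fox \cite{Fox}. Then $G$ acts on $\widehat X$, and $X=\widehat X/DT_5$. Every $y\in\widehat X$ determines a \emph{vanishing subsurface} $N(y)\subset S$, the union of the Milnor fibres. The following properties are read off from the charts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S:cover} The map $q$ is a covering over each stratum. Each $x\in X$ has arbitrarily small neighbourhoods $U$ such that every component of $q^{-1}(U)$ contains exactly one preimage of $x$. These components form neighbourhood bases.
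\item\label{S:semi} $N(y)$ is locally constant over each stratum, and $N(y')\subseteq N(y)$ whenever $y'$ is close to $y$.
\item Mapping classes supported on $N(y)$ fix $y$, and act on the chart at $q(y)$ through $L$.
\end{enumerate}

\begin{notation}
The morphism $\overline M_3\to\Mps$ lifts to a continuous equivariant map from the augmented Teichm\"uller space to $\widehat X$. For a multicurve $\mu$, let $X_\mu\subset X$ be the image of the locus where every curve of $\mu$ is pinched. This is a connected set, fixed pointwise by $r_c$ for all $c\in\mu$. It is a point if $\mu$ is a pants decomposition.
\end{notation}

\section{Curvature of weight two variations}\label{sec:curvature}

In this Section only, $X$ is any simply connected complex manifold with a proper and cocompact holomorphic action of a group $\Gamma$.

\subsection{Definitions}
A (polarised, complex) \emph{variation of Hodge structure} on $X$ consists of a vector space $V$ with a Hermitian form $h$, and a smooth $h$-orthogonal splitting $X\times V=\bigoplus_k E^k$, subject to two conditions. Firstly, $(-1)^kh$ is positive definite on $E^k$. This defines the \emph{Hodge metric} $\langle\cdot,\cdot\rangle$, which we take to be linear in the first variable. Secondly, the trivial connection splits as $\nabla+\theta+\theta^*$, where $\nabla$ preserves each $E^k$, the $(1,0)$-form $\theta$ maps $E^k$ to $E^{k+1}$, and $\theta^*$ is the adjoint of $\theta$ for the Hodge metric. We call $k$ the \emph{height}. Our variations will be equivariant under a representation $\Gamma\to\mathrm{PU}(V,h)$.

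Each $E^k$ is a holomorphic bundle with Chern connection $\nabla$. Flatness of the trivial connection gives $\theta\wedge\theta=0$, $d^\nabla\theta=0$, and Griffiths' formula for the curvature of $\nabla$:
\begin{equation}\label{eq:griffiths}
\Omega(\xi,\bar\eta)=\theta_\eta^*\theta_\xi-\theta_\xi\theta_\eta^*.
\end{equation}

\begin{defn}
A variation is of \emph{Calabi--Yau type} if $E^0$ is a line bundle, $E^k=0$ unless $0\le k\le2$, and $\theta\colon TX\to\Hom(E^0,E^1)$ is an isomorphism.
\end{defn}

Given such a variation, we identify $TX$ with $\Hom(E^0,E^1)$. This gives $X$ a $\Gamma$-invariant metric. If $e$ is a local holomorphic section of $E^0\subset X\times V$, then $-\log h(e,e)$ is a potential for this metric, which is therefore K\"ahler and real-analytic. Moreover, the map $\varphi\colon X\to\mathbb P(V)$ sending $x$ to $E^0_x$ is a holomorphic immersion. The \emph{Yukawa coupling} is the holomorphic symmetric form
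\[
Y(\xi,\eta)=\theta_\xi\theta_\eta\in\Hom(E^0,E^2).
\]
By \eqref{eq:griffiths}, the curvature tensor $R(\xi,\bar\eta,u,\bar v)=\langle\Omega(\xi,\bar\eta)u,v\rangle$ of $X$ is
\begin{equation}\label{eq:R}
R(\xi,\bar\eta,u,\bar v)=\langle Y(\xi,u),Y(\eta,v)\rangle-\langle\xi,\eta\rangle\langle u,v\rangle-\langle\xi,v\rangle\langle u,\eta\rangle.
\end{equation}

\begin{defn}
Let $\D$ be the unit disc, with the metric of potential $-\log(1-|z|^2)$. A \emph{bidisc} in $X$ is a holomorphic, isometric, totally geodesic immersion $\iota\colon\D\times\D\to X$.
\end{defn}

\begin{thm}\label{thm:curvature}
If $X$ carries a variation of Calabi--Yau type, then $X$ has non-positive sectional curvature, and every flat plane in $X$ lies in the image of a bidisc.
\end{thm}

The two assertions are Lemmas~\ref{lem:npc} and~\ref{lem:flat} below.

\subsection{Bounding the Yukawa coupling}

\begin{lemma}\label{lem:yukawa}
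For all tangent vectors $\xi,\eta$ we have $|Y(\xi,\eta)|\le|\xi||\eta|$. Moreover, if $u,w$ are unit vectors with $|Y(u,u)|=|Y(u,w)|=1$, then $w\in\C u$.
\end{lemma}

\begin{proof}
By cocompactness, $|Y(\xi,\xi)|$ attains a maximum $m$ over unit vectors, say at $\xi\in T_xX$. We may assume that $m>0$. Set $\nu=Y(\xi,\xi)/m$, and extend $\xi$ to a local holomorphic vector field with $\nabla\xi=0$ at $x$.

Every non-vanishing holomorphic section $s$ of a Hermitian bundle satisfies
\[
(\partial\bar\partial\log|s|^2)(\xi,\bar\xi)\ge-\langle\Omega(\xi,\bar\xi)s,s\rangle/|s|^2,
\]
with equality where $\nabla s=0$. For $s=\xi$, the right-hand side at $x$ is $2-m^2$ by \eqref{eq:R}. For $s=Y(\xi,\xi)$ it is $1+|\theta_\xi^*\nu|^2$ by \eqref{eq:griffiths}, and this is at least $1+m^2$ because $\langle\theta_\xi^*\nu,\xi\rangle=m$. Since $\log|Y(\xi,\xi)|^2-2\log|\xi|^2$ has a maximum at $x$, we get
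\[
0\ge(1+m^2)-2(2-m^2)=3(m^2-1).
\]
Thus $m\le1$. For unit vectors $\xi,\eta$, polarisation gives $4|Y(\xi,\eta)|\le|\xi+\eta|^2+|\xi-\eta|^2=4$.

For the ``moreover'' part, let $v\perp u$ and expand the inequality
\[
|Y(u+tv,u+tv)|^2\le(1+|t|^2|v|^2)^2
\]
for small $t\in\C$. The first-order term shows that $Y(u,v)\perp Y(u,u)$. Averaging the second-order term over the argument of $t$ shows that $|Y(u,v)|^2\le|v|^2/2$. So, writing $w=au+v$, we have $1\le|a|^2+|v|^2/2$, which forces $v=0$.
\end{proof}

We identify the real tangent bundle with $TX$, so that the Riemannian metric is $\re\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lem:npc}
Let $\xi,\eta$ be orthonormal for the Riemannian metric, so that $\langle\xi,\eta\rangle=i\omega$ with $\omega\in\R$. The sectional curvature of the plane they span is
\begin{equation}\label{eq:K}
K=|Y(\xi,\eta)|^2-\re\langle Y(\xi,\xi),Y(\eta,\eta)\rangle-1-3\omega^2,
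\end{equation}
and $K\le0$. Furthermore, set $u_\pm=(\xi\pm i\eta)/\sqrt2$. If $K=0$, then $\omega=0$, $Y(u_+,u_-)=0$, and $|Y(u_\pm,u_\pm)|=1$.
\end{lemma}

\begin{proof}
We have $K=\re\big(R(\xi,\bar\eta,\eta,\bar\xi)-R(\eta,\bar\xi,\eta,\bar\xi)\big)$, so \eqref{eq:K} follows from \eqref{eq:R}. Next,
\[
Y(u_\pm,u_\pm)=\tfrac12\big(Y(\xi,\xi)-Y(\eta,\eta)\big)\pm iY(\xi,\eta),\qquad
Y(u_+,u_-)=\tfrac12\big(Y(\xi,\xi)+Y(\eta,\eta)\big).
\]
By the parallelogram law, \eqref{eq:K} becomes
\[
K=\tfrac12|Y(u_+,u_+)|^2+\tfrac12|Y(u_-,u_-)|^2-|Y(u_+,u_-)|^2-1-3\omega^2.
\]
As $|u_\pm|^2=1\pm\omega$, Lemma~\ref{lem:yukawa} bounds the sum of the first two terms by $1+\omega^2$. Hence $K\le-|Y(u_+,u_-)|^2-2\omega^2$, and the equality case is as stated.
\end{proof}

\subsection{Flats lie in bidiscs}

\begin{lemma}\label{lem:flat}
Every flat plane $F\subset X$ lies in the image of a bidisc.
\end{lemma}

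\begin{proof}
Let $s,t$ be Euclidean coordinates on $F$, with parallel coordinate fields $\xi,\eta$. By Lemma~\ref{lem:npc} we have $\langle\xi,\eta\rangle=0$, so $E^0$ is flat over $F$. Choose a parallel unit section $e$ of $E^0$, and use it to view tangent vectors as sections of $E^1$ and values of $Y$ as sections of $E^2$. The fields $u_\pm$ are parallel, and the sections $\nu_\pm=Y(u_\pm,u_\pm)$ have norm one.

\medskip
\textbf{Step 1: $\nu_+$ and $\nu_-$ are parallel and proportional.}
Let $\partial_\pm=(\partial_s\pm i\partial_t)/\sqrt2$, seen as sections of $TF\otimes\C$. Write $\nabla_\pm$ for the corresponding covariant derivatives, and $\theta_\pm=\theta_{u_\pm}$. Then $\theta(\partial_\pm)=\theta_\pm$ and $\theta^*(\partial_\pm)=\theta_\mp^*$. The equation $d^\nabla\theta=0$ reads $\nabla_-\theta_+=\nabla_+\theta_-$. Applying it to $u_+$ gives $\nabla_-\nu_+=\nabla_+Y(u_-,u_+)=0$. On $E^2$, flatness gives $[\nabla_-,\nabla_+]=\theta_+\theta_+^*-\theta_-\theta_-^*$. Therefore
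\[
0=\partial_-\partial_+|\nu_+|^2=|\nabla_+\nu_+|^2+|\theta_+^*\nu_+|^2-|\theta_-^*\nu_+|^2.
\]
By Lemma~\ref{lem:yukawa}, $|\theta_+^*\nu_+|=1\ge|\theta_-^*\nu_+|$. Hence $\nu_+$ is parallel and $w=\theta_-^*\nu_+$ is a unit vector. Since $\langle Y(u_-,w),\nu_+\rangle=1$, we have $Y(u_-,w)=\nu_+$, so $w\in\C u_-$ by Lemma~\ref{lem:yukawa}. Thus $\nu_-$ is a multiple of $\nu_+$, and it is parallel by symmetry.

\medskip
\textbf{Step 2: $\varphi(F)$ lies on a quadric.}
Rotating the coordinates multiplies $u_+$ and $u_-$ by opposite phases, so we can arrange that $\nu_-=-\nu_+$. Then $Y(\xi,\xi)=Y(\eta,\eta)=0$, and $\nu=Y(\xi,\eta)$ is a parallel unit section. By Lemma~\ref{lem:yukawa}, $\theta_\xi^*\nu=\eta$ and $\theta_\eta^*\nu=\xi$. As $V$-valued functions, our four sections therefore satisfy
\[
\partial_s(e,\xi,\eta,\nu)=(\xi,e,\nu,\eta),\qquad \partial_t(e,\xi,\eta,\nu)=(\eta,\nu,e,\xi).
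\]
Solving, we find that $\varphi(s,t)=\sigma(\tanh s,\tanh t)$, where
\[
\sigma(z,w)=[\,e_0+z\xi_0+w\eta_0+zw\nu_0\,]
\]
and the subscript denotes the value at the origin. The form $h$ takes the value $(1-|z|^2)(1-|w|^2)$ on the vector in brackets.

\medskip
\textbf{Step 3: complexifying.}
Let $U\subset X$ be a small neighbourhood of the origin of $F$. The holomorphic map $\sigma$ sends small real points into the complex submanifold $\varphi(U)$, so it sends all small points there. Thus $\iota=\varphi^{-1}\circ\sigma$ is a germ of holomorphic isometric immersion $\D\times\D\to X$.

Now let $\xi,\eta$ denote its unit coordinate directions at any point, and let $\mathrm{II}$ be its second fundamental form. As $\sigma$ is affine in each variable, $Y(\xi,\xi)=Y(\eta,\eta)=0$. By \eqref{eq:R}, the Gauss equations read
\[
-2=-2-|\mathrm{II}(\xi,\xi)|^2=-2-|\mathrm{II}(\eta,\eta)|^2,\qquad 0=|Y(\xi,\eta)|^2-1-|\mathrm{II}(\xi,\eta)|^2.
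\]
So $\mathrm{II}=0$ by Lemma~\ref{lem:yukawa}, and $\iota$ agrees near the origin with $\exp\circ\, d\iota_0\circ\exp_0^{-1}$. The latter map is real-analytic and defined on all of $\D\times\D$. It is therefore a bidisc, and its image contains $F$.
\end{proof}

\section{The Fibonacci variation}\label{sec:CY}

We return to the manifold $X$ of Proposition~\ref{prop:X}. The goal of this Section is the following.

\begin{thm}\label{thm:CY}
$X$ carries a $\Gamma$-equivariant variation of Calabi--Yau type. In particular, it has a $\Gamma$-invariant K\"ahler metric of non-positive sectional curvature.
\end{thm}

Our starting point is the next result. It is a special case of the main theorem of \cite{God24}, and also follows from the rigidity of $\rho$ \cite{God23} by Simpson's theory \cite{Sim}.

\begin{thm}[Godfard]
There is a $\rho$-equivariant variation of Hodge structure on $\T$ with underlying vector space $V$.
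\end{thm}

This variation descends to $X^\circ$. It has no monodromy around $X-X^\circ$, so it extends to $X$ by Griffiths' removable singularity theorem \cite[Theorem 9.5]{Gri}.

\subsection{Heights}
Over $X_\mu$, the Hodge decomposition is invariant under the twists about $\mu$, whose joint eigenspaces are the blocks of $\mu$. So each block is a subvariation over $X_\mu$. In particular, if $P$ is a pants decomposition, then each non-zero block $V(P,\lambda)$ is a line with a well-defined height at the point $X_P$.

\begin{lemma}\label{lem:fourholed}
Up to replacing $\rho$ by its complex conjugate, the following holds. Let $\mu$ consist of five curves and have a four-holed sphere $Z$ in its complement, and let $U$ be a two-dimensional block of $\mu$.
\begin{enumerate}
\item Over $X_\mu$, the block $U$ is the sum of two lines of consecutive heights, and the lower line is the uniformising map of the orbifold in \ref{F:triangle}.
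\item At the point $X_{\mu\cup c}$, where $c\subset Z$, the lower line is the one on which $c$ has colour $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{F:triangle}, the monodromy of $U$ is irreducible and not unitary, so $U$ has two consecutive heights. The lower line defines an equivariant holomorphic map from the universal cover of the $(5,5,5)$ orbifold to one of the two invariant discs in $\mathbb P(U)$. It descends to a holomorphic homotopy equivalence of closed Riemann surfaces, so it is a biholomorphism.

The twist $T_c$ rotates the universal cover about its fixed point, by an angle $\pm2\pi/5$ which depends only on orientation conventions. On the other hand, its derivative there is $\zeta$ if the lower line has colour $\tau$, and is $\zeta^{-1}$ otherwise. So this colour is independent of $\mu$, $U$, and $c$. Passing to the conjugate variation reverses the heights, and hence switches the colour.
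\end{proof}

\begin{lemma}\label{lem:heights}
After a shift of all heights, the line $V(P,\lambda)$ has height $2-t(\lambda)/2$, where $t(\lambda)$ is the number of pairs of pants whose three boundary curves have colour $\tau$.
\end{lemma}

\begin{proof}
Let $\Lambda_P$ be the operator which multiplies $V(P,\lambda)$ by its height plus $t(\lambda)/2$. Let $\mu\subset P$ have five curves. We claim that $\Lambda_P$ acts on each block $U$ of $\mu$ by a scalar which does not depend on $P\supset\mu$.

If $U$ is a line, then its height is constant over $X_\mu$, and $t$ is determined by the colours of $\mu$. If $U$ is a plane coming from a one-holed torus, then $X_\mu$ is a point, fixed by a copy of $W$ which acts irreducibly on $U$. So $U$ has a single height, and again $t$ is determined by $\mu$. If $U$ is a plane coming from a four-holed sphere, then changing the colour of the sixth curve from $0$ to $\tau$ increases $t$ by two, and lowers the height by one by Lemma~\ref{lem:fourholed}. This proves the claim.

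Since the pants graph is connected \cite{HT}, the operator $\Lambda_P$ does not depend on $P$. It therefore commutes with $\rho(G)$, and is a scalar by \ref{F:irreducible}.
\end{proof}

Let $P$ be a pants decomposition dual to the complete graph on four vertices. Then $t(\lambda)\in\{0,2,4\}$. It equals $4$ when no curve has colour $0$, and it equals $2$ exactly when one curve has colour $0$. So the heights are $0,1,2$, and the bundles $E^0$ and $E^1$ have ranks one and six, in agreement with \cite{God24}.

\subsection{The Kodaira--Spencer map}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
It remains to show that $\theta\colon TX\to\Hom(E^0,E^1)$ is an isomorphism. Its determinant is a section of the line bundle
\[
\mathcal L=\det\Hom(E^0,E^1)\otimes(\det TM)^{-1}
\]
over $M$. This section does not vanish at the image of $X_P$, for $P$ as above. Indeed, by Lemma~\ref{lem:fourholed}, the tangent line to $X_{P-c}$ is sent onto the line where only $c$ has colour $0$, and these six lines span $E^1$. As $M$ is compact and connected, it now suffices to prove that $\mathcal L$ is torsion.

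The rational Picard group of $M_3$ has rank one \cite{AC}, so that of $\Mps$ has rank at most two. Moreover, every $\Gamma/\Gamma_0$-equivariant line bundle on $M$ has a power which descends to $\Mps$. We shall therefore test $\mathcal L$ on two curves. They are the images of $X_\mu$, where $\mu$ has five curves, its complement contains a four-holed sphere $Z$, and one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $S-Z$ is a four-holed sphere with boundary $c_1,\dots,c_4$, containing the fifth curve $c_0$;
\item $S-Z$ consists of a pair of pants with boundary $c_1,c_2,c_3$, and of a one-holed torus with boundary $c_4$, containing the fifth curve $c_0$.
\end{enumerate}
In both cases, all curves in the interior of $Z$ are non-separating in $S$. By the charts, we get a closed Riemann surface $C$ immersed in $M$, with a map $C\to\overline M_{0,4}$ ramified exactly over the three boundary points, with order five. After passing to a finite unramified cover, we may assume that the monodromy along $C$ does not permute nodes, blocks, or branches of the boundary divisor. Let $d$ be the degree of $C\to\overline M_{0,4}$. We measure degrees of bundles on $C$ in units of $d/5$. By the Riemann--Hurwitz formula, $TC$ has degree $-2$.

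\medskip
\textbf{The tangent bundle.}
The tangent line at a marked point has degree $-1$ on $\overline M_{0,4}$. The smoothing parameter of a node lies in the tensor product of the tangent lines to the two branches, and the coordinate on $M$ is its fifth root. So each node on $\partial Z$ contributes $-1$ to the normal bundle of $C$, while the node $c_0$ in case (a) contributes $0$.

In case (b), the cusp contributes a plane bundle $N$. The discriminant $4a^3+27b^2$ has weight twelve with respect to the tangent line of the normalisation at the cusp. (Equivalently, the boundary divisor of $\Mps$ pulls back to $\delta_0+12\delta_1$ on $\overline M_3$; see \cite{HH}.) On $M$, the discriminant is the product of the fifth powers of the twelve linear forms defining the mirrors of $W$. Hence the twelve corresponding quotients of $N$ have total degree $-12$. Any two of them have direct sum $N$, so $N$ has degree $-2$.

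Altogether, $TM$ has degree $-2-4=-6$ in case (a), and $-2-3-2=-7$ in case (b).

\medskip
\textbf{The Hodge bundles.}
For two blocks $U,U'$ of $\mu$, the bundle $\Hom(U,U')$ is flat on $C$. So all the bundles $\Hom(E^0,U)$ have the same slope. For the block with no colour $0$, Lemma~\ref{lem:fourholed} shows that the two graded pieces are $\mathcal O_C$ and $TC$, so this slope is $-1$. By Lemma~\ref{lem:heights}, the following blocks contribute to $\Hom(E^0,E^1)$.
\begin{itemize}
\item The block with no colour $0$ contributes its upper line, of degree $-2$.
\item In case (a), the four blocks where exactly one of $c_1,\dots,c_4$ has colour $0$, and $c_0$ has colour $\tau$, are lines of degree $-1$. The block where only $c_0$ has colour $0$ is a plane, and contributes its lower line, of degree $0$.
\item In case (b), there are five lines of degree $-1$. In three of them, exactly one of $c_1,c_2,c_3$ has colour $0$, and all other curves have colour $\tau$. In the other two, $c_4$ has colour $0$, the curves $c_1,c_2,c_3$ have colour $\tau$, and $c_0$ has either colour.
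\end{itemize}
So $\Hom(E^0,E^1)$ has degree $-6$ in case (a) and $-7$ in case (b).

\medskip
Thus $\mathcal L$ has degree zero on both curves. The two curves are independent as functionals on equivariant line bundles, since $\det TM$ has degrees $(-6,-7)$ while $\det\Hom(E^0,V)$ has degrees $(-\dim V,-\dim V)$. Hence $\mathcal L$ is torsion, as required.
\end{proof}

\section{Flats and product regions}\label{sec:flats}

From now on $X$ carries the metric from Theorem~\ref{thm:CY}, which makes it a Hadamard manifold. We freely use standard facts on CAT(0) spaces \cite{BH}. In particular $\Gamma_0$ is torsion-free, so every infinite subgroup of $\Gamma$ contains an element of infinite order, and every such element has an axis.

\subsection{Mirrors and product regions}
For a non-separating curve $c$, the \emph{mirror} $H_c$ is the fixed set of $r_c$. It is a convex complex hypersurface, and hence an irreducible component of $X-X^\circ$. The family of mirrors is locally finite. The mirrors through $q(y)$ are the $H_c$ with $c\subset N(y)$. In the chart at $q(y)$ they are the reflection hyperplanes of $L$, one for each annulus and twelve for each torus. Consequently, a connected set whose points all lie on the same mirrors is contained in one stratum.

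\begin{defn}
A multicurve $\mu$ is \emph{halving} if $S-\mu$ has two components of Euler characteristic $-2$, called \emph{halves}, and every curve of $\mu$ is adjacent to both. The associated \emph{product region} is $\Pi_\mu=\bigcap_{c\in\mu}H_c$.
\end{defn}

There are two $G$-orbits of halving multicurves. Either $|\mu|=2$ and the halves are two-holed tori, or $|\mu|=4$ and the halves are four-holed spheres. In both cases some mapping class swaps the halves. Notice also that two disjoint connected subsurfaces of Euler characteristic at most $-2$ always lie in the two halves of a halving multicurve. Indeed, their complement is a union of annuli, and we can take the cores of those annuli which join one subsurface to the other.

The points of $\Pi_\mu$ lying on no further mirror form a single stratum, which is open and dense in $\Pi_\mu$. We call these points \emph{generic}.

\begin{lemma}\label{lem:stabiliser}
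The stabiliser of $\Pi_\mu$ in $\Gamma$ is the image of the stabiliser of $\mu$. It is virtually a cocompact lattice in $\mathrm{PU}(n,1)^2$, where $n=2$ if $|\mu|=2$ and $n=1$ if $|\mu|=4$. In particular, it is residually finite.
\end{lemma}

\begin{proof}
Take $y\in\widehat X$ such that $N(y)$ is a neighbourhood of $\mu$. If $g\in G$ preserves $\Pi_\mu$, then $y$ and $gy$ lie over the same stratum. By \ref{S:cover} and \ref{S:semi}, some element of $DT_5$ sends $g\mu$ to $\mu$. This proves the first assertion.

The stabiliser acts cocompactly on $\Pi_\mu$ by local finiteness. A deformation preserving the nodes of $\mu$ is the same as a pair of deformations of the two pointed halves. So, by the charts, $\Pi_\mu$ is an orbifold cover of $\mathcal O\times\mathcal O$, where $\mathcal O$ is the orbifold obtained from $\overline M_{1,2}$ or $\overline M_{0,4}$ by the construction of Proposition~\ref{prop:X}. This orbifold is a compact quotient of the ball $\B^n$. For $n=1$ this is classical, and for $n=2$ it is due to Livn\'e; see \cite{DM} for both. As $\Pi_\mu$ is simply connected, it is biholomorphic to $\B^n\times\B^n$. Its stabiliser in $\Gamma_0$ acts on it freely and cocompactly, so it is a lattice in $\Aut(\B^n\times\B^n)$. Residual finiteness follows from Malcev's theorem.
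\end{proof}

\begin{lemma}\label{lem:intersections}
If $q(y)$ lies in a product region $\Pi$, then $\Pi=\Pi_\mu$ for some $\mu$ consisting of cores of annular components of $N(y)$. Moreover, two distinct product regions meet in at most one point.
\end{lemma}

\begin{proof}
Generic points of $\Pi$ near $q(y)$ lift to points near $y$. By \ref{S:semi}, $\Pi=\Pi_\mu$ for some halving multicurve $\mu\subset N(y)$. No curve of $\mu$ lies in a torus component of $N(y)$, as it would then have the same half on both sides.

Suppose that $q(y)$ lies in two distinct product regions. We get distinct halving multicurves $\mu,\mu'$ which do not cross. If a component of $S-(\mu\cup\mu')$ had Euler characteristic $-2$, it would be a half for both, since no curve of $\mu\cup\mu'$ has the same component on its two sides. This would force $\mu=\mu'$. Hence $\mu\cup\mu'$ is a pants decomposition, and $q(y)$ is a zero-dimensional stratum. So the intersection of the two product regions is discrete, and it is also convex.
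\end{proof}

\begin{lemma}\label{lem:parallel}
Let $\Pi$ be a product region. Every geodesic line at bounded distance from $\Pi$ is contained in $\Pi$. In particular, if $g\in\Gamma$ has infinite order and preserves $\Pi$, then all axes of $g$ lie in $\Pi$.
\end{lemma}

\begin{proof}
A line at bounded distance from $\Pi$ and not contained in it would bound a flat strip orthogonal to $\Pi$. So it suffices to show that $K=-1$ on every plane spanned by a unit vector $\xi$ tangent to $\Pi=\Pi_\mu$ and a unit vector $\eta$ normal to it.

Let $J$ be the group generated by $\{r_c\}_{c\in\mu}$. The normal space is the sum of lines $N_c$, for $c\in\mu$, where $r_c$ acts on $N_c$ with order five and the other generators act trivially. By Lemma~\ref{lem:heights}, $E^0$ lies in the block with no colour $0$. By equivariance, for $0\ne v\in N_c$ both $\theta_v$ and $Y(\xi,v)$ map $E^0$ into the block where only $c$ has colour $0$. By \ref{F:dimensions}, this block is a line for both kinds of halving multicurve. As $\theta_v\ne0$ on $E^0$, the line lies in $E^1$, so $Y(\xi,v)=0$. Hence $Y(\xi,\eta)=0$.

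Furthermore, $Y(\xi,\xi)$ is $J$-invariant, while $Y(\eta,\eta)$ has no $J$-invariant component, so the two are orthogonal. Since $\langle\xi,\eta\rangle=0$, Equation~\eqref{eq:K} gives $K=-1$.
\end{proof}

\subsection{How bidiscs meet mirrors}

\begin{lemma}\label{lem:grid}
Let $\iota$ be a bidisc and $H$ a mirror. Then $\iota^{-1}(H)$ is either empty, or all of $\D\times\D$, or of the form $\{a\}\times\D$ or $\D\times\{b\}$.
\end{lemma}

\begin{proof}
Outside the first two cases, $\iota^{-1}(H)$ is a convex complex curve. At one of its points, let $\xi,\eta$ be the unit coordinate directions, and let $u=\alpha\xi+\beta\eta$ span its tangent line. We must show that $\alpha\beta=0$, so suppose otherwise.

By \eqref{eq:R} and the curvature of $\D\times\D$, we have $Y(\xi,\xi)=Y(\eta,\eta)=0$, and $\nu=Y(\xi,\eta)$ has norm one. The reflection $r$ in $H$ fixes $Y(u,u)=2\alpha\beta\nu$, so it preserves the symmetric form $Q=\langle Y(\cdot,\cdot),\nu\rangle$. If $v\ne0$ is normal to $H$, then $r$ multiplies $v$ by a primitive fifth root of unity, and it follows that $Q(v,\cdot)=0$. On the other hand, Lemma~\ref{lem:yukawa} implies that $Q(\cdot,\eta)=\langle\cdot,\xi\rangle$ and $Q(\cdot,\xi)=\langle\cdot,\eta\rangle$. So $v$ is orthogonal to both $\xi$ and $\eta$, and the bidisc lies in $H$, a contradiction.
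\end{proof}

\begin{notation}
For a bidisc $\iota$, let $A(\iota)$ be the set of all $a\in\D$ such that $\{a\}\times\D$ is the preimage of a mirror. Define $B(\iota)$ similarly, using the discs $\D\times\{b\}$. Both are closed and discrete subsets of $\D$.
\end{notation}

\begin{lemma}\label{lem:infinite}
For every bidisc $\iota$, both $A(\iota)$ and $B(\iota)$ are infinite.
\end{lemma}

\begin{proof}
Give the space of bidiscs the compact-open topology. The group $\Gamma$ acts cocompactly on it by the Arzel\`a--Ascoli theorem. Suppose that $\iota_n\to\iota$. As transverse intersections are stable, Lemma~\ref{lem:grid} shows that every point of $B(\iota)$ is a limit of points of $B(\iota_n)$, and similarly for $A$. Moreover, by local finiteness, for large $n$ every mirror containing the image of $\iota_n$ also contains that of $\iota$.

By symmetry, it suffices to rule out a bidisc with $B$ finite. Given one, reparametrise the second factor so that $B$ leaves every compact set, translate by $\Gamma$, and pass to a limit. This gives a bidisc with $B=\emptyset$. Among such bidiscs, choose one contained in as many mirrors as possible, and call it $\iota_0$. We may assume that some disc $\D_0\subset\D$ around $0$ misses $A(\iota_0)$.

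Let $\mathcal K$ be the closure of the orbit of $\iota_0$ under $\Gamma$ and under reparametrisations of the second factor. For every $\iota\in\mathcal K$ we have $B(\iota)=\emptyset$ and $A(\iota)\subseteq A(\iota_0)$, and by maximality $\iota$ lies in the same number of mirrors as $\iota_0$. Hence $\iota(\D_0\times\D)$ lies in a single stratum, which is a locally constant function of $\iota$. All these strata are then translates of one stratum $\Sigma$.

Consider the pointed normalisation of a curve in $\Sigma$. A component with Euler characteristic $-1$ is a three-pointed sphere, as there are no elliptic tails. So either one or two components have moduli.

\medskip
\textbf{One component has moduli.} Then $\Sigma$ and its translates carry the Weil--Petersson metric of a single Teichm\"uller space, which has negative sectional curvature \cite{Wol}, and hence negative bisectional curvature. The function $\iota\mapsto\|\partial_z\iota(0,0)\|_{WP}$ is continuous and $\Gamma$-invariant on $\mathcal K$, so it has a maximum at some $\iota$. Then $w\mapsto\log\|\partial_z\iota(0,w)\|^2_{WP}$ has a maximum at $0$. But this function is strictly subharmonic, because $\partial_z\iota$ is a holomorphic vector field along an immersed disc and the bisectional curvature is negative. This is a contradiction.

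\medskip
\textbf{Two components have moduli.} Then each is a four-pointed sphere or a two-pointed torus. The coarse moduli spaces of these, with unordered marked points, are affine. Embed each of them in some $\C^N$, and let $\psi$ be the sum over the two components of the squared norm of the moduli point. The function $\iota\mapsto\psi(\iota(0,0))$ has a maximum at some $\iota\in\mathcal K$. By the maximum principle, both moduli points are constant on $\iota(\{0\}\times\D)$. This is impossible, as $\iota$ is an immersion.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $\iota$ be a bidisc. There are non-separating curves $\alpha_a$ and $\beta_b$ on $S$, for $a\in A(\iota)$ and $b\in B(\iota)$, such that
\[
\iota^{-1}(H_{\alpha_a})=\{a\}\times\D,\qquad \iota^{-1}(H_{\beta_b})=\D\times\{b\},
\]
and every $\alpha_a$ is disjoint from every $\beta_b$.
\end{lemma}

\begin{proof}
Write $A=A(\iota)$ and $B=B(\iota)$. By Lemma~\ref{lem:grid}, each of the sets $(\D-A)\times(\D-B)$, $\{a\}\times(\D-B)$, and $(\D-A)\times\{b\}$ is mapped into a single stratum. Fix $z_0\notin A$, $w_0\notin B$, and a lift $y_0\in\widehat X$ of $\iota(z_0,w_0)$. For each $a\in A$, choose a path $p_a\colon[0,1]\to\D$ from $z_0$ to $a$ which meets $A$ only at its endpoint. Choose paths $p'_b$ from $w_0$ to each $b\in B$ in the same way.

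By \ref{S:cover}, the map $(s,t)\mapsto\iota(p_a(s),p'_b(t))$ has a lift on $[0,1)^2$ starting at $y_0$. This lift extends continuously to $[0,1]^2$, again by \ref{S:cover}, since every point of the closed square has arbitrarily small neighbourhoods meeting $[0,1)^2$ in a connected set. Let $y_a$, $y'_b$, and $y_{ab}$ be the images of $(1,0)$, $(0,1)$, and $(1,1)$. Then $y_a$ does not depend on $b$, and $y'_b$ does not depend on $a$. Applying \ref{S:semi} along two sides of the square, we see that $N(y_{ab})$ contains both $N(y_a)$ and $N(y'_b)$.

Choose $\alpha_a\subset N(y_a)$ and $\beta_b\subset N(y'_b)$ whose mirrors have the required preimages. If $\alpha_a$ and $\beta_b$ intersect, they lie in the same torus component of $N(y_{ab})$. At $\iota(a,b)$, the twelve mirrors of this component are cut out by linear forms from one two-dimensional space. Two of these forms pull back to non-zero multiples of $dz$ and $dw$. Any third one then pulls back to a combination of $dz$ and $dw$ with both coefficients non-zero, contradicting Lemma~\ref{lem:grid}.
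\end{proof}

\begin{prop}\label{prop:bidiscs}
The image of every bidisc lies in a product region.
\end{prop}

\begin{proof}
Let $\iota$ be a bidisc, with curves $\alpha_a$ and $\beta_b$ as in Lemma~\ref{lem:disjoint}. By Lemma~\ref{lem:infinite}, there are infinitely many distinct reflections $r_{\alpha_a}$. Infinitely many of them come from a single component $Z_1$ of the subsurface filled by the $\alpha_a$. Annuli and one-holed tori have finite image in $\Gamma$, so $\chi(Z_1)\le-2$. Similarly, the subsurface filled by the $\beta_b$ has a component $Z_2$ with $\chi(Z_2)\le-2$. These two subsurfaces are disjoint, so they lie in the halves of a halving multicurve $\mu$.

The reflections $r_{\alpha_a}$ with $\alpha_a\subset Z_1$ generate an infinite group preserving $\Pi_\mu$. Let $g$ be an element of infinite order in this group. Let $\ell$ be any geodesic line in one of the discs $\iota(\{z\}\times\D)$. Each $r_{\alpha_a}$ fixes $\iota(\{a\}\times\D)$ pointwise, so it has bounded displacement on $\ell$. Hence so does $g$.

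It follows that $g$ preserves the union $\R\times X'$ of all lines parallel to $\ell$, and acts on the first factor by a translation. This set is closed and convex, so it contains an axis of $g$. The displacement of $g$ is constant on each line $\R\times\{x'\}$, so one of these lines lies in the union of the axes of $g$. By Lemma~\ref{lem:parallel}, this line lies in $\Pi_\mu$, and then so does $\ell$. Such lines $\ell$ cover the image of $\iota$.
\end{proof}

\subsection{Relative hyperbolicity}
We use the following criterion of Hindawi, Hruska, and Kleiner.

\begin{thm}[{\cite[Theorem A.0.1]{HK}}]\label{thm:HK}
Let a group act geometrically on a CAT(0) space, and let $\mathcal F$ be an invariant family of unbounded, closed, convex subsets. Suppose that:
\begin{itemize}
\item every flat of dimension at least two lies in a uniform neighbourhood of a member of $\mathcal F$;
\item for every $r$, the $r$-neighbourhoods of distinct members of $\mathcal F$ have uniformly bounded intersection.
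\end{itemize}
Then the group is hyperbolic relative to the stabilisers of a set of orbit representatives for $\mathcal F$.
\end{thm}

\begin{thm}\label{thm:relhyp}
$\Gamma$ is hyperbolic relative to $\{P_1,P_2\}$, where $P_1$ and $P_2$ are the stabilisers of one product region of each kind.
\end{thm}

\begin{proof}
We apply Theorem~\ref{thm:HK} to the family of product regions. By Theorem~\ref{thm:curvature} and Proposition~\ref{prop:bidiscs}, every flat plane lies in a product region. A flat of higher dimension is a union of planes through a common line, so it lies in a single product region by Lemma~\ref{lem:intersections}.

If the second condition failed, there would be arbitrarily long geodesic segments in the $r$-neighbourhoods of two distinct product regions. Translate their midpoints into a compact set. By local finiteness, the two product regions are constant along a subsequence, and in the limit we find a line at bounded distance from both. By Lemma~\ref{lem:parallel} it lies in both, contradicting Lemma~\ref{lem:intersections}.
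\end{proof}

Together with Theorem~\ref{thm:CY} and Lemma~\ref{lem:stabiliser}, this proves Theorem~\ref{thmintro:relhyp}.

\section{Dehn filling}\label{sec:filling}

We first identify the elements that we want to survive in the quotient. Call a four-holed sphere in $S$ \emph{unbalanced} if one of its boundary curves separates $S$. There are finitely many $G$-orbits of these. None of them lies in a half, because a four-holed sphere in a half is either the whole half or the complement of a non-separating curve in it.

\begin{lemma}\label{lem:trichotomy}
Let $Z$ be a connected subsurface with $\chi(Z)\le-2$. Then $Z$ is duplicable if and only if it lies in a half. If it does not, then it contains an unbalanced four-holed sphere.
\end{lemma}

\begin{proof}
The first assertion follows from the remarks after the definition of a halving multicurve. Suppose that $Z$ does not lie in a half.

If $\chi(Z)=-2$, then $S-Z$ has no component of Euler characteristic $-2$, so it has two components of Euler characteristic $-1$. They cannot both be pairs of pants, as $Z$ has at most four boundary curves. So some boundary curve of $Z$ cuts off a one-holed torus. Then either $Z$, or the complement of a non-separating curve in $Z$, is an unbalanced four-holed sphere.

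If $\chi(Z)\le-3$, then $Z$ contains a five-holed sphere. Its complement in $S$ has Euler characteristic $-1$ and five boundary curves, so one of its components is an annulus. A curve in the five-holed sphere enclosing the two ends of this annulus separates $S$, and cuts off an unbalanced four-holed sphere.
\end{proof}

\begin{lemma}\label{lem:loxodromic}
If $Z$ is an unbalanced four-holed sphere, then the image of $\MCG(Z|S)$ in $\Gamma$ contains an element of infinite order which preserves no product region.
\end{lemma}

\begin{proof}
The image is infinite by \ref{F:triangle}, so it contains an element $g$ of infinite order. The components of $S-Z$ are annuli, pairs of pants, and one-holed tori. Hence there is $y\in\widehat X$ such that $S-N(y)$ consists of $Z$ and possibly a pair of pants. The intersection $\Sigma$ of the mirrors through $q(y)$ is a convex complex curve preserved by $g$, so it contains an axis of $g$.

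If $g$ preserved a product region $\Pi$, then this axis would lie in $\Pi$ by Lemma~\ref{lem:parallel}. As $\Sigma$ and $\Pi$ are complex and convex, we would get $\Sigma\subseteq\Pi$. By Lemma~\ref{lem:intersections}, $N(y)$ would contain a halving multicurve, so $Z$ would lie in a half, a contradiction.
\end{proof}

\begin{thm}\label{thm:filling}
There is an epimorphism $\phi\colon G\to\overline\Gamma$ onto a non-elementary hyperbolic group, factoring through $\Gamma$, with the following property. If $Z$ is a connected subsurface other than a pair of pants, then $\phi(\MCG(Z|S))$ is finite if and only if $Z$ is duplicable.
\end{thm}

\begin{proof}
Choose an element $g_i\in\Gamma$ as in Lemma~\ref{lem:loxodromic} for each $G$-orbit of unbalanced four-holed spheres. In a relatively hyperbolic group, an element of infinite order which is not conjugate into a peripheral lies in a maximal virtually cyclic subgroup, and this subgroup can be added to the peripheral structure \cite[Corollary 1.7]{Osi06}. Starting from Theorem~\ref{thm:relhyp} and treating the $g_i$ in turn, we find that $\Gamma$ is hyperbolic relative to $\{P_1,P_2,Q_1,\dots,Q_m\}$, where the $Q_j$ are virtually cyclic and each $g_i$ is conjugate into some $Q_j$.

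By \cite[Theorem 1.1]{Osi07}, there is a finite set $F\subset\Gamma-\{1\}$ such that the following holds. If we kill a normal subgroup of each peripheral, avoiding $F$, then the quotients of the peripherals embed in the resulting group, which is hyperbolic relative to them. By Lemma~\ref{lem:stabiliser}, we can choose normal subgroups $N_i\unlhd P_i$ of finite index which avoid $F$. We use the trivial subgroup of each $Q_j$, and set
\[
\overline\Gamma=\Gamma/\langle\langle N_1,N_2\rangle\rangle.
\]
This group is hyperbolic relative to finite and virtually cyclic subgroups, so it is hyperbolic. Each $g_i$ has infinite order in it. Moreover, $G$ is perfect \cite{Pow}, while every infinite virtually cyclic group surjects onto $\Z/2$. Hence $\overline\Gamma$ is non-elementary.

In genus three, all annuli and one-holed tori are duplicable, and they already have finite image in $\Gamma$. So let $\chi(Z)\le-2$, and apply Lemma~\ref{lem:trichotomy}. If $Z$ is duplicable, then $\MCG(Z|S)$ maps into a conjugate of $P_1$ or $P_2$, and has finite image in $\overline\Gamma$. Otherwise its image contains a conjugate of some $g_i$, and is infinite.
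\end{proof}

This proves Theorems~\ref{thmintro:main} and~\ref{thmintro:largest}. We conclude with Corollary~\ref{corintro:residual}.

\begin{cor}\label{cor:residual}
Let $K$ be the mapping class group of a genus three surface with finitely many punctures, or the Torelli group of $S$. Then $K$ is fully residually non-elementary hyperbolic.
\end{cor}

\begin{proof}
The natural map $K\to G\to\overline\Gamma$ has finite-index image. For punctured surfaces it is onto. For the Torelli group, notice that the quotient of $\Gamma$ by its image is the quotient of $\mathrm{Sp}_6(\Z)$ by the fifth powers of transvections, which is finite \cite{Men}.

The group $K$ is residually finite \cite{Gro}, so any finite subset of $K$ injects into some finite quotient $Q$. It then injects into the image of $K$ in $\overline\Gamma\times Q$. This image has finite index in the product, and is therefore non-elementary hyperbolic.
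\end{proof}

\end{document}
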